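\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ceil}[1]{\left\lceil{#1}\right\rceil}
\newcommand{\Grow}{\textsc{Grow}}
\newcommand{\Cover}{\textsc{Cover}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Subquadratic Algorithms for Optimal Roundtrip Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study how fast one can approximate all shortest cycles of a weighted directed
graph with $n$ nodes and $m$ edges. A roundtrip spanner of stretch $\alpha$ is a
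subgraph that preserves, up to a factor $\alpha$, the length of the shortest
closed walk through every pair of nodes. Stretch $2k-1$ is possible with
$\Ot(n^{1+1/k})$ edges, which is optimal under the Erd\H{o}s girth conjecture.
For $k\ge 3$ the fastest known construction, by Cen, Duan and Gu [ICALP'20],
takes $\Ot(mn)$ time. The faster algorithm of Chechik, Liu, Rotem and Sidford
[STOC'20] has stretch $O(k\log k)$.

We give two randomized algorithms with the optimal stretch and size. The first is
polynomially faster than $mn$ for every $k\ge3$, and takes
$\Ot(\min\{m\sqrt n,n^2\})$ time for $k\ge 6$. The second takes
$\Ot\big(m\,n^{O(\sqrt{\log k/k})}\big)$ time. Hence, for every $\eps>0$ and
every large enough $k$, an optimal roundtrip spanner can be found in
$\Ot(m^{1+\eps})$ time.
\end{abstract}

\section{Introduction}

This paper is about approximating the short cycles of a graph with $n$ nodes and
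$m$ edges. In its simplest form the problem asks for one cycle whose length is
close to the \emph{girth} $g$, the length of a shortest cycle. We consider the
form that asks for a sparse subgraph containing a short closed walk through
\emph{every} pair of nodes that has one. Our graphs are weighted and directed.

For unweighted undirected graphs, Itai and Rodeh~\cite{IR} find a cycle of length
at most $g+1$ in $O(n^2)$ time. Dahlgaard, Knudsen and St\"ockel~\cite{DKS} asked
what accuracy is possible in subquadratic time, and how close to linear time a
constant factor can be obtained. They gave a $(1+\eps,O(1))$-approximation in
subquadratic time and a $2^k$-approximation in $\Ot(n^{1+1/k})$ time. Kadria,
Roditty, Sidford, Vassilevska Williams and Zwick~\cite{KRSVZ} later found a cycle
of length at most $2k\ceil{g/2}$ within the latter time bound. In undirected
graphs, preserving all distances is just as cheap: a subgraph with stretch $2k-1$
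and $O(kn^{1+1/k})$ edges can be built in $O(km)$ expected time~\cite{BS}.

A directed graph need not have a sparse subgraph that approximates its distances,
but it always has one that approximates its cycles. The \emph{roundtrip distance}
$r(x,y)=d(x,y)+d(y,x)$, introduced by Cowen and Wagner~\cite{CW}, is the length of
a shortest closed walk through $x$ and $y$. A subgraph $H$ is a \emph{roundtrip
spanner of stretch $\alpha$} if $r_H(x,y)\le\alpha\cdot r(x,y)$ for all $x,y$.
Roditty, Thorup and Zwick~\cite{RTZ} obtained stretch $2k+\eps$ with
$\Ot(n^{1+1/k})$ edges, and Cen, Duan and Gu~\cite{CDG} reduced the stretch to
$2k-1$. Under the Erd\H{o}s girth conjecture any stretch below $2k+1$ needs
$\Omega(n^{1+1/k})$ edges, already when every edge is present in both directions.
We therefore call a roundtrip spanner with stretch $2k-1$ and $\Ot(n^{1+1/k})$
edges \emph{optimal}.

Both constructions take $\Ot(mn)$ time, and for $k\ge3$ all faster ones that we
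know of give up the optimal trade-off. Pachocki, Roditty, Sidford, Tov and
Vassilevska Williams~\cite{PRSTV} obtained stretch $O(k\log n)$ in
$\Ot(mn^{1/k})$ time. Chechik, Liu, Rotem and Sidford~\cite{CLRS} improved this to
$O(k\log k)$, and asked for stretch $O(k)$ in the same time. Harbuzova, Jin,
Vassilevska Williams and Xu~\cite{HJVX} solved the case $k=2$ in $\Ot(m\sqrt n)$
time. For general $k$ they built an \emph{emulator} of stretch $2k-1$ in
$\Ot(n^2)$ time. An emulator may use weighted edges that are not in the graph.
They asked whether even this weaker object can be built faster in sparse graphs.

\subsection{Our contribution}

We take up the two questions of~\cite{DKS} for all cycles of a directed graph.
What stretch is possible in subquadratic time? And how close to linear time can
one get without losing anything in stretch or size?

Throughout, $k$ is a fixed integer and the edge weights are integers between $1$
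and $W$. The notation $\Ot$ hides powers of $\log(nW)$ and constants that depend
on $k$. Our algorithms are randomized and succeed with high probability. The first
result shows that, in sparse graphs, subquadratic time suffices for the optimal
stretch.

\begin{theorem}\label{thm:small}
An optimal roundtrip spanner can be computed in time
\[
\Ot(mn^{2/3})\ \text{ for } k=3,\qquad
\Ot(mn^{3/k})\ \text{ for } k\in\{4,5\},\qquad
\Ot\big(\min\{m\sqrt n,\,n^2\}\big)\ \text{ for } k\ge 6 .
\]
\end{theorem}

For $k\ge6$ this is the best possible time in dense graphs, up to logarithmic
factors. Every spanner is an emulator, so Theorem~\ref{thm:small} also answers the
question of~\cite{HJVX} for all $k\ge3$. Our main result is that the running time
approaches linear as $k$ grows.

\begin{theorem}\label{thm:large}
There is an absolute constant $c$ such that, for every $k\ge2$, an optimal
roundtrip spanner can be computed in time $\Ot\big(m\,n^{c\sqrt{\log k/k}}\big)$.
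\end{theorem}

To our knowledge, no earlier algorithm reached even stretch $O(k)$ with
$\Ot(n^{1+1/k})$ edges, for all $k$, in time $O(mn^{0.99})$.
Table~\ref{tab} compares the bounds.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Stretch & Time & Reference\\
\midrule
$2k+\eps$ & $\Ot(mn)$ & \cite{RTZ}\\
$2k-1$ & $\Ot(mn)$ & \cite{CDG}\\
$O(k\log n)$ & $\Ot(mn^{1/k})$ & \cite{PRSTV}\\
$O(k\log k)$ & $\Ot(mn^{1/k})$ & \cite{CLRS}\\
$3$ \ (for $k=2$) & $\Ot(m\sqrt n)$ & \cite{HJVX}\\
\midrule
$2k-1$ \ (for $k\ge 6$) & $\Ot(\min\{m\sqrt n,n^2\})$ & Theorem~\ref{thm:small}\\
$2k-1$ & $\Ot\big(m\,n^{O(\sqrt{\log k/k})}\big)$ & Theorem~\ref{thm:large}\\
\bottomrule
\end{tabular}
\caption{Constructions of roundtrip spanners with $\Ot(n^{1+1/k})$ edges.}
\label{tab}
\end{table}

Our spanners are unions of trees, and each pair of nodes is handled by one root.
This gives the following corollary, whose proof is in Appendix~\ref{app}.

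\begin{corollary}\label{cor:labels}
Within the time of either theorem one can assign labels to the nodes, with
$\Ot(n^{1+1/k})$ words in total, such that the labels of $x$ and $y$ determine a
number between $r(x,y)$ and $(2k-1)\,r(x,y)$.
\end{corollary}

Both algorithms grow a roundtrip ball until it stops expanding, as
in~\cite{RTZ,CDG}. The obstacle is that Dijkstra's algorithm can visit the whole
graph when the roundtrip ball is tiny. For Theorem~\ref{thm:large} we confine the
search to the pieces of a coarse cover, whose radius is $K\ll k$ times too large.
Growing the ball piece by piece would multiply the stretch by $K$. Instead we
search exactly inside the pieces, for as long as this is cheap compared with the
current ball. When it is expensive, we absorb the pieces. The radius then grows by
about $2K$ units, but the ball gains more than $2K$ ordinary steps would have
gained, so nothing is lost in the stretch. The cover has to survive the deletion
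of finished balls, and for this we construct it in a form that can be reapplied to
its own pieces.

We fall short in two respects. The exponent in Theorem~\ref{thm:large} is larger
than the $1/k$ asked for in~\cite{CLRS}, and our constant $c$ is so large that
Theorem~\ref{thm:small} is the better bound for moderate $k$. Moreover, we do not
improve the time for approximating the girth alone. In particular we do not settle
the question of~\cite{DKS} about additive error $O(1)$ in truly subquadratic time.

\subsection{Related work}

For weighted undirected graphs, a $2k/3$-approximation of the girth takes
$\Ot(m+n^{1+2/k})$ time~\cite{KRV}, and this was recently made
deterministic~\cite{Kadria}. For directed graphs, \cite{CLRS} gives an
$O(k\log k)$-approximation in $\Ot(m^{1+1/k})$ time. Dalirrooyfard and Vassilevska
Williams~\cite{DV} improved the constants, and showed that a factor below $2$
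needs $m^{2-o(1)}$ time under the $k$-Cycle Hypothesis. Chechik and
Lifshitz~\cite{CL} gave a $2$-approximation in $\Ot(\min\{m\sqrt n,n^2\})$ time.
They have since approximated all roundtrip distances within a factor $3$ in
$\Ot(m\sqrt n+n^2)$ time~\cite{CL26}.

We borrow several tools, and prove each in the form that we need. Growing and
deleting balls goes back to Awerbuch and Peleg~\cite{AP}. Lemma~\ref{lem:top}, and
the order in which we pick centers, are the device of~\cite{CDG} for reaching
stretch exactly $2k-1$. The test in Lemma~\ref{lem:test}, and its use for thinning
a dense graph in rounds, come from~\cite{CL}. Lemma~\ref{lem:cover} adapts the
cover algorithm of~\cite{CLRS}, which combines sampling with the region growing of
Seymour~\cite{Sey}. Finally, Wulff-Nilsen~\cite{WN} used a coarse spanner to speed
up the construction of undirected distance oracles of optimal stretch, and a
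similar balance gives him an exponent of order $1/\sqrt k$.

\section{Preliminaries}\label{sec:prelim}

No closed walk leaves a strongly connected component, so we assume that $G=(V,E)$
is simple and strongly connected. Thus $n\le m\le n^2$. We put $\lambda=n^{1/k}$
and assume $\lambda>2$, since otherwise $G$ itself has $O(n)$ edges. Let $\kappa$
be an integer that is a large constant times $\log(nW)$, with $n$ taken from the
original input. Each probabilistic claim below uses fresh random choices and fails
with probability $\mathrm{poly}(n)\,e^{-\kappa}$. By a union bound we may assume
that all of them hold.

A \emph{tour} is a closed walk. For a subgraph $F$ we write $d_F$ for its
distances, $r_F(x,y)=d_F(x,y)+d_F(y,x)$, and
\[
B_F(u,t)=\{v : r_F(u,v)\le t\}.
\]
We drop the subscript of $r$ when $F=G$. The function $r_F$ is symmetric and obeys
the triangle inequality. If a tour of length $\ell$ in $F$ contains $x$ and $y$,
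then $r_F(x,y)\le\ell$. It follows that the shortest paths between $u$ and any
$v\in B_F(u,t)$, in both directions, stay inside $B_F(u,t)$. So a shortest-path
out-tree and in-tree of $u$ can be restricted to this ball. Their union is the
\emph{double tree} $T_F(u,t)$. It has fewer than $2|B_F(u,t)|$ edges and preserves
$r_F(u,v)$ for every $v$ in the ball.

We write $\deg(x)$ for the out-degree of $x$ in $G$, and
$\vol(X)=\sum_{x\in X}\deg(x)\ge|X|$. Dijkstra's algorithm in $G[X]$, in either
direction, takes $\Ot(\vol(X))$ time. A \emph{mass function} is a map
$\mu:V\to[1,\infty)$ with $\mu(V)\le2n$, where $\mu(X)=\sum_{x\in X}\mu(x)$. An
example is $\mu_G(x)=1+n\deg(x)/m$. A set of mass at least $\theta$ is missed by
$\ceil{2\kappa n/\theta}$ independent draws, each proportional to $\mu$, with
probability at most $e^{-\kappa}$.

Both algorithms begin in the same way. Draw a set $A$ of $\ceil{2\kappa\lambda}$
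nodes proportionally to $\mu_G$. For each $a\in A$ add to the spanner $H$ a double
tree with root $a$ that spans $V$. This takes $\Ot(m\lambda)$ time and adds
$\Ot(n\lambda)$ edges. For $v\notin A$ let $\rho(v)$ be the largest integer with
$(k-1)\rho(v)<\min_{a\in A}r(v,a)$. For $v\in A$ let $\rho(v)=0$.

\begin{lemma}[\cite{CDG}]\label{lem:top}
\begin{enumerate}[label=(\roman*),nosep]
\item For every $v\notin A$ we have
$\mu_G\big(B_G(v,(k-1)\rho(v))\big)<\lambda^{k-1}$.
\item If $r(x,y)>\rho(x)$, then $r(a,x)+r(a,y)\le(2k-1)\,r(x,y)$ for some
$a\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $v$, the set $A$ meets the smallest ball around $v$ of mass at least
$\lambda^{k-1}$. The ball in (i) avoids $A$, so its mass is smaller. For (ii), let
$a\in A$ be closest to $x$. Distances are integers, so
$r(a,x)\le(k-1)(\rho(x)+1)\le(k-1)\,r(x,y)$. Now use
$r(a,y)\le r(a,x)+r(x,y)$.
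\end{proof}

The other pairs are treated one \emph{scale} at a time. The scales are the powers
of $\frac{2k-1}{2k-2}$, from $1$ up to the first that exceeds $2nW$. There are
$\Ot(1)$ of them.

\begin{definition}
A \emph{demand} at scale $R$ is a pair $(x,y)$ of distinct nodes with
$r(x,y)\le\min\{R,\rho(x)\}$, together with a fixed tour of length $r(x,y)$
through $x$ and $y$. It is \emph{served} once we have added to $H$ a double tree
$T$, with some root $u$, such that $r_T(u,x)+r_T(u,y)\le(2k-2)R$.
\end{definition}

A pair not covered by Lemma~\ref{lem:top}(ii) is a demand at the smallest scale
$R\ge r(x,y)$, and there $(2k-2)R\le(2k-1)\,r(x,y)$. So it is enough to
\emph{serve all demands of one scale $R$ with $\Ot(n\lambda)$ edges}. We fix $R$
from now on.

The algorithms maintain a set $U$ of \emph{live} nodes, initially $V$. The
invariant is that the tour of each unserved demand lies in $G[U]$. We are done
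when $U$ is empty. Nodes are deleted from $U$ only by the following operation,
which we call \emph{carving}.

\begin{lemma}\label{lem:carve}
Let $S\subseteq B_F(u,t)$ and $t+s\le(k-1)R$. Suppose that every tour of an
unserved demand that meets $S$ lies in $F$ and has length at most $s$. Then adding
$T_F(u,t+s)$ to $H$ and deleting $S$ from $U$ preserves the invariant.
\end{lemma}

\begin{proof}
All nodes of such a tour lie in $B_F(u,t+s)$, so its demand becomes served.
\end{proof}

\begin{definition}\label{def:grow}
The procedure \Grow{} picks a live node $u$ with the largest value $\rho(u)$ and
puts $s=\min\{R,\rho(u)\}$. It starts with $S=\{u\}$, $t=0$, $h=0$, and the graph
$F$ consisting of $u$ alone. It then repeats the following \emph{step}.
\begin{enumerate}[nosep]
\item Add edges of $G[U]$ to $F$, so that $F$ contains every tour of an unserved
demand that meets $S$.
\item Compute $S^+=B_F(u,t+s)\cap U$ with Dijkstra's algorithm in $F$.
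\item If $|S^+|\ge\lambda^{h+1}$, replace $(S,t,h)$ by $(S^+,t+s,h+1)$. Otherwise
add $T_F(u,t+s)$ to $H$, delete $S$ from $U$, and stop.
\end{enumerate}
\end{definition}

Our algorithms differ in how they carry out item~1. Note that $S$ only grows, and
that $S\subseteq B_F(u,t)$ at all times. Every unserved demand $(x,y)$ has $x$
live, so its length is at most $\min\{R,\rho(x)\}\le s$ by the choice of $u$.

\begin{lemma}\label{lem:grow}
\Grow{} stops with $h\le k-2$ and $t+s\le(k-1)R$. It preserves the invariant, and
it adds fewer than $2\lambda|S|$ edges when it deletes $S$.
\end{lemma}

\begin{proof}
We always have $t=hs$ and $|S|\ge\lambda^h$. If $u\in A$, then $s=0$ and the first
step stops. If $u\notin A$ and $h$ reached $k-1$, then $S$ would be a set of at
least $\lambda^{k-1}$ nodes in $B_G(u,(k-1)\rho(u))$, against
Lemma~\ref{lem:top}(i). Hence $t+s=(h+1)s\le(k-1)R$, and Lemma~\ref{lem:carve}
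applies. The double tree has fewer than
$2|S^+|<2\lambda^{h+1}\le2\lambda|S|$ edges.
\end{proof}

\section{Optimal stretch in subquadratic time}\label{sec:small}

Here we prove Theorem~\ref{thm:small}. The first lemma says that a ball can be
found at a cost proportional to the mass of the ball of twice the radius. We prove
it in Appendix~\ref{app}.

\begin{lemma}[after \cite{CL}]\label{lem:test}
Let $G'$ be a subgraph of $G$ with at most $m'$ edges, where $m'\ge n$. Let $\mu$
be a mass function, let $1\le\theta\le n$, and let a number $s(v)\ge0$ be given
for each node $v$. In $\Ot(m'n/\theta)$ time we can build a test that takes nodes
$v,x$ and a number $\delta\ge d_{G'}(v,x)$, answers in $\Ot(1)$ time, and has the
following properties for every $v$.
\begin{enumerate}[label=(\alph*),nosep]
\item It accepts whenever $\delta+d_{G'}(x,v)\le s(v)$.
\item The nodes $x$ that it accepts for some $\delta$ have total mass at most
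$\theta+\mu\big(B_{G'}(v,2s(v))\big)$.
\end{enumerate}
\end{lemma}

We use the test to prune Dijkstra's algorithm from $v$ in $G'$. When a node $x$ is
extracted with key $\delta$, we scan its out-edges only if $(v,x,\delta)$ is
accepted. Let $P(v)$ be the set of scanned nodes. A roundtrip ball contains the
shortest paths to its nodes. By (a) and induction along these paths, every node of
$B_{G'}(v,s(v))$ is extracted with its true distance and accepted. Thus
$P(v)\supseteq B_{G'}(v,s(v))$, and (b) bounds the mass of $P(v)$. The search takes
$\Ot(1)$ time per scanned node and edge.

The second lemma gets rid of large balls. Call $G'\subseteq G[U]$ a \emph{working
graph} if its node set is $U$ and it contains the tours of all unserved demands.
Nodes deleted from $U$ are also deleted from $G'$.

\begin{lemma}\label{lem:light}
Let $k\ge4$. Let $G'$ be a working graph with at most $m'$ edges, where $m'\ge n$.
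Let $\mu$ be a mass function and $2\lambda^3\le\theta\le n$. By carving, in
$\Ot(m'n/\theta)$ time and with at most $4\lambda n$ new edges in $H$, we can
ensure that $\mu(B_{G'}(v,2R))\le4\theta$ for every live $v$.
\end{lemma}

\begin{proof}
Call a live node $u$ \emph{heavy} if $\mu(B_{G'}(u,2R))\ge\theta$. Balls only
shrink, so a node that is not heavy never becomes heavy.

Suppose that $u$ is heavy, and write $B_h=B_{G'}(u,hR)$. Some
$h\in\{2,\dots,k-2\}$ satisfies $|B_{h+1}|<\lambda\,\mu(B_h)$. Otherwise, since
the mass of a set is at least its size, we would get
$|B_{k-1}|\ge\lambda^{k-3}\theta\ge2n$. We apply Lemma~\ref{lem:carve} with
$F=G'$, $S=B_h$, $t=hR$ and $s=R$. This takes $\Ot(m')$ time, adds fewer than
$2\lambda\,\mu(B_h)$ edges, and deletes mass at least $\theta$. So there are at
most $2n/\theta$ such carvings, and they add at most $4\lambda n$ edges.

To find the heavy nodes we keep a list $I$ of suspects, initially $U$, and work in
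rounds. A round makes $\ceil{8n/\theta}+16\kappa$ trials. Each trial picks a
uniformly random node of $I$, tests in $\Ot(m')$ time whether it is heavy, and
carves if it is. While more than half of $I$ is heavy, a trial succeeds with
probability more than $1/2$. At most $2n/\theta$ trials can succeed. By a Chernoff
bound, at most half of $I$ is heavy after the trials.

We then draw $O(\kappa n/\theta)$ nodes proportionally to $\mu$, and run
Dijkstra's algorithm to and from the live ones. For each live $v$ we count the
draws that fall in $B_{G'}(v,2R)$. By a Chernoff bound, the count distinguishes
mass below $\theta$ from mass above $4\theta$. We can therefore drop from $I$ all
nodes that are not heavy, while dropping no live node whose ball has mass above
$4\theta$. The list halves in each round, and a round takes $\Ot(m'n/\theta)$
time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
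First let $k\ge4$, and put $\theta_0=2\max\{\sqrt n,\lambda^3\}$. We have
$\theta_0\le n$ because $n>2^k$. The working graph starts as $G$.

We begin by thinning it. Let $\theta$ run through the numbers $2^j\theta_0\le n$
with $j\ge0$, in decreasing order. We maintain that all out-degrees are at most
$10\theta$ when $\theta$ is reached, which is clear for the first value. Apply
Lemma~\ref{lem:light} and then Lemma~\ref{lem:test}, with $\mu\equiv1$,
$s(v)=R$ and $m'=\min\{m,10n\theta\}$. Delete from $G'$ each edge $(v,x)$ for
which the test rejects $(v,x,\delta)$, where $\delta$ is the weight of the edge.
By (a), no edge of a tour of length at most $R$ is deleted, so $G'$ is still a
working graph. By (b), all out-degrees are now at most $5\theta$. Each value of
$\theta$ costs $\Ot(\min\{mn/\theta_0,n^2\})$ time.

Now $G'$ has at most $m'=\min\{m,5n\theta_0\}$ edges. Apply the two lemmas once
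more, with $\theta=\theta_0$, $s(v)=R$ and
\[
\mu(x)=1+\frac{n}{m'}\cdot(\text{out-degree of $x$ in $G'$}).
\]
Compute $P(v)$ for every live $v$. Its mass is at most $5\theta_0$, so its nodes
have at most $5\theta_0m'/n$ out-edges in $G'$. It contains every tour through $v$
of length at most $R$ in $G'$.

Finally, call \Grow{} until $U$ is empty. In item~1 of a step, add
$G'[P(x)\cap U]$ to $F$ for every $x\in S$. A call has fewer than $k$ steps, and
every node that enters $S$ is deleted when the call ends. So all the calls
together take $\Ot(m'\theta_0)$ time.

Since $n/\theta_0\le\theta_0$, the total time is
$\Ot(\min\{m\theta_0,n\theta_0^2\})$, which gives the stated bounds. We use
Lemma~\ref{lem:light} $O(\log n)$ times, and by Lemma~\ref{lem:grow} the calls to
\Grow{} add at most $2\lambda n$ edges. So we add $\Ot(n\lambda)$ edges.

Now let $k=3$. Apply Lemma~\ref{lem:test} to $G$, with $\mu=\mu_G$,
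$\theta=n^{2/3}$ and $s(v)=\rho(v)$. By Lemma~\ref{lem:top}(i), every $v\notin A$
has $\mu_G(P(v))\le2n^{2/3}$. All these sets are therefore found in
$\Ot(mn^{2/3})$ time. Put $P(v)=\{v\}$ for $v\in A$, and call \Grow{} until $U$ is
empty. A step with $h=0$ adds $G[P(u)\cap U]$ to $F$, which is enough because
$s\le\rho(u)$. These steps take $\Ot(mn^{2/3})$ time in total. A step with $h=1$
adds all of $G[U]$. It is the last step of its call, and the call deletes at least
$n^{1/3}$ nodes. So there are at most $n^{2/3}$ such steps, each of cost $\Ot(m)$.
\end{proof}

\section{Optimal stretch in near-linear time}\label{sec:large}

We turn to Theorem~\ref{thm:large}. Fix the parameters
\[
\eps=\sqrt{\frac{\log_2k}{k}},\qquad p=k^2,\qquad \tau=m^{1/p},\qquad
L=\ceil{\log_{1+\eps}p},\qquad K=8L+1 .
\]
A \emph{piece} is a set $X$ of nodes, together with a double tree $T_X$ on $X$ in
which every node has roundtrip distance at most $KR$ from the root. The next lemma
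covers all short tours by pieces. The important feature is (b): the sum of the
$(1+\eps)$th powers of the volumes grows only by a factor $O(\tau)$, which is far
below $m^{\eps}$. This is what will let us apply the lemma $k$ times in a row.

\begin{lemma}\label{lem:cover}
Given a nonempty set $X\subseteq V$, we can compute in
$\Ot(\tau^2\vol(X)^{1+\eps})$ time a family $\Cover(X)$ of pieces inside $X$ such
that
\begin{enumerate}[label=(\alph*),nosep]
\item every tour of length at most $R$ in $G[X]$ has all its nodes in one piece;
\item $\sum_{X'\in\Cover(X)}\vol(X')^{1+\eps}\le2\tau(p+1)\vol(X)^{1+\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\vol(X)$ and $D=LR$. We shrink a set $Y$, initially $X$, until it is empty.
This is done in two stages.

\medskip\noindent\emph{Stage 1.}
Draw a set $\Sigma$ of $\ceil{4\kappa\tau}$ nodes of $Y$, proportionally to their
degrees. Run Dijkstra's algorithm in $G[Y]$ to and from each of them. Suppose that
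some $z\in\Sigma$ has $\vol(B_{G[Y]}(z,8D))\ge M/(2\tau)$. Then output
$B_{G[Y]}(z,8D+R)$ as a piece, delete $B_{G[Y]}(z,8D)$ from $Y$, and repeat the
stage with a fresh sample. This happens at most $2\tau$ times. Each tour of length
at most $R$ in $G[Y]$ that loses a node lies in the piece just output.

\medskip\noindent\emph{Stage 2.}
We reach this stage when no node of the sample $\Sigma$ has such a ball. Let $Y^*$
be the set $Y$ at that moment, and write $d$ and $B$ for distances and balls in
$G[Y^*]$. While $Y$ is not empty, pick any $v\in Y$ and define
\[
O_v=\{x\in Y^*: d(v,x)\le D\},\qquad
P_i=\{x\in Y^*: d(x,z)\le D+iR\ \text{ for all } z\in\Sigma\cap O_v\}.
\]
Note that $v\in P_0\subseteq P_1\subseteq\cdots$. Let $Z_i$ be the set of nodes
that $v$ reaches by a path of length at most $iR$ in $G[Y\cap P_i]$. A tour of
length at most $R$ in $G[Y]$ that meets $Z_i$ lies in $P_{i+1}$, by the triangle
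inequality. Hence it lies in $Z_{i+1}$.

We claim that $\vol(Z_L)\le M/\tau$. For $x\in Y^*$ let
$N_v(x)=\{y\in O_v:d(x,y)>2D\}$. With high probability, $\Sigma$ meets each of the
$O(n^2)$ sets $N_v(x)$ and $B(x,4D)$ that has volume at least $M/(4\tau)$. If
$x\in Z_L$, then $x\in P_L$, so $\Sigma$ avoids $N_v(x)$. As
$Z_L\subseteq O_v$, we get
\[
\vol\big(\{y\in Z_L: d(x,y)>2D\}\big)<\frac{M}{4\tau}
\qquad\text{for every }x\in Z_L .
\]
Average this over $x\in Z_L$, with the degrees as weights, and exchange the two
sums. It follows that some $y\in Z_L$ satisfies
$\vol(\{x\in Z_L:d(x,y)>2D\})<M/(4\tau)$. The displayed bound also holds with $y$
in the role of $x$, and therefore
\[
\vol(B(y,4D))>\vol(Z_L)-\frac{M}{2\tau}.
\]
If $\vol(Z_L)>M/\tau$, then $B(y,4D)$ has volume above $M/(2\tau)$ and contains
some $z\in\Sigma$. But then $B(z,8D)\supseteq B(y,4D)$, and Stage~1 would not have
ended. This proves the claim.

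Put $a_i=\ln(M/\vol(Z_i))$. Then $a_0\le\ln m$ and $a_L\ge(\ln m)/p$. Since
$(1+\eps)^L\ge p$, some $i<L$ has $(1+\eps)a_{i+1}\ge a_i$, that is,
\begin{equation}\label{eq:seymour}
\vol(Z_{i+1})^{1+\eps}\le M^{\eps}\vol(Z_i).
\end{equation}
We compute $Z_0,Z_1,\dots$ up to the first such $Z_{i+1}$. We output the pieces of
a recursive call $\Cover(Z_{i+1})$, and delete $Z_i$ from $Y$.

\medskip\noindent\emph{Analysis.}
Property (a) follows by induction, by considering the first time that a tour loses
a node. The deleted sets $Z_i$ are disjoint. By \eqref{eq:seymour}, the inputs $Z$
of the recursive calls thus satisfy $\sum\vol(Z)^{1+\eps}\le M^{1+\eps}$. The same
bound then holds for every level of the recursion. Volumes drop by a factor $\tau$
from one level to the next, so there are at most $p+1$ levels. A call of volume
$M'$ itself outputs at most $2\tau$ pieces, each of volume at most $M'$. This
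gives (b).

Stage~1 takes $\Ot(\tau^2M)$ time. Membership in $P_j$ is tested in $O(|\Sigma|)$
time from the stored distances, so Dijkstra's algorithm finds $Z_j$ in
$\Ot(\tau\vol(Z_j))$ time. By \eqref{eq:seymour}, Stage~2 takes
$\Ot(\tau M^{1+\eps})$ time apart from the recursion. Summing over the levels
gives the time bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
We first explain how the cover is maintained, and then how \Grow{} uses it.

\medskip\noindent\emph{Maintaining the cover.}
We keep a family $\mathcal P$ of pieces, initially $\Cover(V)$. Pieces may contain
nodes that are no longer live. After each call to \Grow, we replace every piece
$X$ with $|X\cap U|<|X|/\lambda$ by $\Cover(X\cap U)$, or by nothing if $X\cap U$
is empty. So whenever a call starts,
\begin{equation}\label{eq:fresh}
|X\cap U|\ge|X|/\lambda\qquad\text{for all }X\in\mathcal P,
\end{equation}
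and every tour of length at most $R$ in $G[U]$ lies in a piece. Each node has a
list of the pieces containing it, and each piece has a count of its live nodes.

The initial pieces form generation $1$, and the pieces that replace one of
generation $j$ belong to generation $j+1$. A piece of generation $j+1$ has fewer
than $n/\lambda^j$ nodes, so there are at most $k$ generations. By
Lemma~\ref{lem:cover}(b), the sum of $\vol(X)^{1+\eps}$ over generation $j$ is at
most $(2\tau(p+1))^jm^{1+\eps}$. The total volume of all pieces ever created is
therefore at most
\[
\Lambda:=k\,(2\tau(p+1))^k\,m^{1+\eps}=O(m^{1+\eps+1/k}),
\]
and maintaining $\mathcal P$ takes $\Ot(\tau^2\Lambda)$ time.

For the analysis, give each live node the weight
\[
\nu(x)=1+\frac n\Lambda\sum_{X\in\mathcal P:\ x\in X}\frac{\vol(X)}{|X|}.
\]
These weights do not change during a call to \Grow, and $\nu(U)\le2n$ at all
times. Each node is deleted once, so each pair of a node and a piece containing it
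contributes to at most one deleted set. Hence
\begin{equation}\label{eq:total}
\sum\nu(S)\le2n,
\end{equation}
where the sum is over all deleted sets $S$, each weighed when it is deleted.

\medskip\noindent\emph{Growing with jumps.}
Let $J=2K+2$. We call \Grow{} until $U$ is empty, with the following change. At
the start of each iteration, let $\mathcal Q$ be the family of pieces that meet
$S$, and let
\[
q=\frac n\Lambda\sum_{X\in\mathcal Q}\vol(X).
\]
\begin{itemize}
\item If $q<2\lambda^{h+J+1}$, make a \emph{step} as in
Definition~\ref{def:grow}. In item~1, add $G[X\cap U]$ to $F$ for every
$X\in\mathcal Q$. This adds every tour of length at most $R$ in $G[U]$ that meets
$S$.
\item Otherwise make a \emph{jump}. Go through the pieces $X\in\mathcal Q$ in any
order. If at least $|X|/(2\lambda)$ live nodes of $X$ are outside the current set
$S$, then \emph{absorb} $X$: add $T_X$ to $F$ and $X\cap U$ to $S$. At the end,
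increase $t$ by $2KR$ and $h$ by $J$.
\end{itemize}

The set $S$ still only grows. We claim that after each iteration
\begin{equation}\label{eq:inv}
S\subseteq B_F(u,t)\cap U\qquad\text{and}\qquad\nu(S)\ge\lambda^h .
\end{equation}
This holds at the start, and steps preserve it because $\nu(S)\ge|S|$. Consider a
jump. An absorbed piece contains a node of the old set $S$, and any two of its
nodes are within roundtrip distance $2KR$ in $T_X$. This gives the first part. By
\eqref{eq:fresh}, after the jump every $X\in\mathcal Q$ has at least
$|X|/(2\lambda)$ nodes in $S$, whether it was absorbed or not. So
\begin{equation}\label{eq:jump}
\nu(S)\ \ge\ \frac n\Lambda\sum_{X\in\mathcal Q}\frac{\vol(X)}{|X|}\,|X\cap S|
\ \ge\ \frac q{2\lambda},
\end{equation}
which is at least $\lambda^{h+J}$ for the old value of $h$. This proves
\eqref{eq:inv}.

Since $\nu(S)\le2n<\lambda^{k+1}$, we always have $h\le k$. Every iteration but
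the last increases $h$. So a call has at most $k+1$ iterations, and it ends with a
step.

\medskip\noindent\emph{Stretch.}
If a call makes no jump, then Lemma~\ref{lem:grow} applies to it. Suppose that it
makes at least one. A step raises $h$ by $1$ and $t$ by at most $R$. A jump raises
$h$ by $J$ and $t$ by $(J-2)R$. So at the end $t\le(h-2)R\le(k-2)R$, and thus
$t+s\le(k-1)R$. By Lemma~\ref{lem:carve} the invariant is preserved, and all
demands are eventually served.

\medskip\noindent\emph{Size.}
Let $S$ be the set deleted by a call. Its double tree has
$|S^+|<\lambda^{h+1}\le\lambda\,\nu(S)$ live nodes. Its other nodes belong to
absorbed pieces. Each absorbed piece $X$ brought at least $|X|/(2\lambda)$ new
nodes to $S$, so these pieces have at most $2\lambda|S|$ nodes in total. The
double tree thus has at most $6\lambda\,\nu(S)$ edges. By \eqref{eq:total}, all
calls together add at most $12\lambda n$ edges.

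\medskip\noindent\emph{Running time.}
Let $S$ again be the set deleted by a call. Every iteration of the call has
$q\le2\lambda^{J+1}\nu(S)$. For a step this follows from \eqref{eq:inv}, and for a
jump from \eqref{eq:jump}. Listing $\mathcal Q$, scanning its pieces and extending
$F$ take time proportional to $\sum_{X\in\mathcal Q}\vol(X)=q\Lambda/n$. Hence $F$
has $O(\lambda^{J+1}\nu(S)\Lambda/n)$ edges, and the call takes
$\Ot(\lambda^{J+1}\nu(S)\Lambda/n)$ time, including the runs of Dijkstra's
algorithm. By \eqref{eq:total}, all calls together take
$\Ot(\lambda^{J+1}\Lambda)$ time.

This dominates the cost of maintaining $\mathcal P$, since $\tau\le\lambda$. Using
$m\le n^2$, the total time is $\Ot(m\,n^{\gamma})$ with $\gamma=2\eps+(J+3)/k$.
Finally, $\eps\le1$ implies $\log_2(1+\eps)\ge\eps$, so
$L\le1+(2\log_2k)/\eps$. As $J=16L+4$, we conclude that
\[
\gamma\ \le\ 2\eps+\frac{32\log_2k}{\eps k}+\frac{23}{k}
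\ =\ O\!\left(\sqrt{\frac{\log k}{k}}\right). \qedhere
\]
\end{proof}

\section{Conclusion and open problems}

We have shown that the optimal trade-off between the stretch and the size of a
roundtrip spanner does not require $mn$ time for any $k\ge3$, and that the
required time tends to linear as $k$ grows. The main question left open is the
right exponent. Ours comes from balancing the overlap of the cover against the
cost of a step, and it would be interesting to reduce it to $O(\log k/k)$. The
labels of Corollary~\ref{cor:labels} also yield a $(2k-1)$-approximation of the
girth. An exponent $o(\log k/k)$ for them would therefore improve the directed
girth approximation of~\cite{CLRS}. It is also open whether $\Ot(n^2)$ time
suffices for $2\le k\le5$, and whether our algorithms can be derandomized.

\begin{thebibliography}{99}
\small

\bibitem{AP} B.~Awerbuch and D.~Peleg. Sparse partitions. In \emph{FOCS}, 1990.

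\bibitem{BS} S.~Baswana and S.~Sen. A simple and linear time randomized algorithm
for computing sparse spanners in weighted graphs. \emph{Random Structures \&
Algorithms}, 30(4), 2007.

\bibitem{CDG} R.~Cen, R.~Duan, and Y.~Gu. Roundtrip spanners with $(2k-1)$
stretch. In \emph{ICALP}, 2020.

\bibitem{CL} S.~Chechik and G.~Lifshitz. Optimal girth approximation for dense
directed graphs. In \emph{SODA}, 2021.

\bibitem{CL26} S.~Chechik and G.~Lifshitz. Roundtrip all-pairs shortest paths in
directed graphs. arXiv:2611.05311, 2026.

\bibitem{CLRS} S.~Chechik, Y.~P. Liu, O.~Rotem, and A.~Sidford. Constant girth
approximation for directed graphs in subquadratic time. In \emph{STOC}, 2020.
arXiv:1907.10779.

\bibitem{CW} L.~Cowen and C.~Wagner. Compact roundtrip routing in directed
networks. \emph{Journal of Algorithms}, 50(1), 2004.

\bibitem{DKS} S.~Dahlgaard, M.~B.~T. Knudsen, and M.~St\"ockel. New subquadratic
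approximation algorithms for the girth. arXiv:1704.02178, 2017.

\bibitem{DV} M.~Dalirrooyfard and V.~Vassilevska Williams. Conditionally optimal
approximation algorithms for the girth of a directed graph. In \emph{ICALP}, 2020.
arXiv:2004.11445.

\bibitem{HJVX} A.~Harbuzova, C.~Jin, V.~Vassilevska Williams, and Z.~Xu. Improved
roundtrip spanners, emulators, and directed girth approximation. In \emph{SODA},
2024. arXiv:2310.20473.

\bibitem{IR} A.~Itai and M.~Rodeh. Finding a minimum circuit in a graph.
\emph{SIAM Journal on Computing}, 7(4), 1978.

\bibitem{Kadria} A.~Kadria. Deterministic girth approximation in weighted
undirected graphs. arXiv:2610.13452, 2026.

\bibitem{KRSVZ} A.~Kadria, L.~Roditty, A.~Sidford, V.~Vassilevska Williams, and
U.~Zwick. Algorithmic trade-offs for girth approximation in undirected graphs. In
\emph{SODA}, 2022.

\bibitem{KRV} A.~Kadria, L.~Roditty, and V.~Vassilevska Williams. Tighter bounds
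for weighted and unweighted shortest cycle approximation. In \emph{ESA}, 2026.
arXiv:2607.00938.

\bibitem{PRSTV} J.~Pachocki, L.~Roditty, A.~Sidford, R.~Tov, and V.~Vassilevska
Williams. Approximating cycles in directed graphs: Fast algorithms for girth and
roundtrip spanners. In \emph{SODA}, 2018. arXiv:1611.00721.

\bibitem{RTZ} L.~Roditty, M.~Thorup, and U.~Zwick. Roundtrip spanners and
roundtrip routing in directed graphs. \emph{ACM Transactions on Algorithms}, 4(3),
2008.

\bibitem{Sey} P.~D. Seymour. Packing directed circuits fractionally.
\emph{Combinatorica}, 15(2), 1995.

\bibitem{WN} C.~Wulff-Nilsen. Approximate distance oracles with improved
preprocessing time. In \emph{SODA}, 2012.

\end{thebibliography}

\appendix
\section{Omitted proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
All distances and balls here refer to $G'$. Draw independent sequences
$\Sigma_1,\dots,\Sigma_b$, where $b=3\kappa$. Each consists of
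$\ceil{2\kappa n/\theta}$ nodes of $G'$ drawn proportionally to $\mu$. Compute the
distances to and from all drawn nodes, and the strongly connected components of
$G'$. This takes $\Ot(m'n/\theta)$ time.

Fix $v$. For nodes $x$ and $z$ in the component of $v$, say that $z$ \emph{beats}
$x$ if
\[
2d(v,z)+d(z,x)\le2d(v,x)+d(x,z).
\]
Exchanging $x$ and $z$ reverses the inequality. So of any two nodes at least one
beats the other, and each node beats itself. Let $N_0$ be the set of nodes $x$ in
the component of $v$ with $r(v,x)>2s(v)$. For $i=1,\dots,b$, let $z_i$ be the
first node of $\Sigma_i$ that lies in $N_{i-1}$, and let $N_i$ consist of the
nodes of $N_{i-1}$ that $z_i$ does not beat. If there is no such $z_i$, let
$N_i=N_{i-1}$. We call the nodes $z_i$ the \emph{guards} of $v$. The stored
distances tell us in $O(b)$ time whether a drawn node lies in $N_{i-1}$. So the
guards of all nodes are found in $\Ot(n^2/\theta)$ time.

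The test rejects $(v,x,\delta)$ if $x$ is outside the component of $v$, or if some
guard $z$ of $v$ satisfies
\begin{equation}\label{eq:reject}
2d(v,z)+d(z,x)\le2\delta+d(x,z).
\end{equation}

For (a), suppose that $\delta+d(x,v)\le s(v)$. Then $x$ is in the component of
$v$. If \eqref{eq:reject} held, then $d(x,z)\le d(x,v)+d(v,z)$ would give
$d(v,z)+d(z,x)\le2\delta+d(x,v)$, and hence
\[
r(v,z)\le d(v,z)+d(z,x)+d(x,v)\le2(\delta+d(x,v))\le2s(v).
\]
This is impossible, because guards lie in $N_0$.

For (b), note that $\delta\ge d(v,x)$, so an accepted node is not beaten by any
guard. It therefore lies in $B(v,2s(v))\cup N_b$, and it remains to show that
$\mu(N_b)<\theta$. Condition on $N_{i-1}$, and suppose that its mass is at least
$\theta$. Then $z_i$ exists with probability at least $1-e^{-\kappa}$. When it
exists, it is distributed in $N_{i-1}$ proportionally to $\mu$, so by symmetry it
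beats at least half of the mass of $N_{i-1}$ in expectation. Thus the conditional
expectation of $\mu(N_i)$ is at most $\frac23\mu(N_{i-1})$. By Markov's
inequality, $\mu(N_b)\ge\theta$ has probability at most
$2n(2/3)^{b}\le2ne^{-\kappa}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:labels}]
For each double tree $T$ that we add, with root $u$, and each node $x$ of $T$,
store the name of $T$ and the value $r_T(u,x)$ in the label of $x$. Our bounds on
the number of edges were obtained by counting the nodes of the double trees, so
the labels have $\Ot(n^{1+1/k})$ words in total. For $x\ne y$, return the minimum
of $r_T(u,x)+r_T(u,y)$ over the trees named in both labels. This is at least
$r(x,y)$ by the triangle inequality. It is at most $(2k-1)\,r(x,y)$, either by
Lemma~\ref{lem:top}(ii) or because the pair is a served demand at the smallest
scale $R\ge r(x,y)$.
\end{proof}

\end{document}
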